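# The obstacle problem for the fractional Laplacian with supercritical drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove free boundary regularity in the obstacle problem for $(-\Delta)^s+b\cdot\nabla$ when $s<1/2$, so that the drift is the leading term. The free boundary splits into a closed singular set and an open $C^{1,\alpha}$ regular set. The $C^{1,\alpha}$ regularity holds also at the regular points where the drift is tangent to the free boundary. For almost every obstacle the singular set has zero $\mathcal H^{n-2}$ measure, and in the plane it is empty. These two results hold for all $s\in(0,1)$ and for general kernels. For $s<1/2$ the optimal regularity of solutions is Lipschitz. For $s<1/4$ the free boundary fails to be $C^{1,1}$ for an open set of smooth obstacles.

## 1. Introduction

Let $s\in(0,1)$, $b\in\mathbb R^n$ and $q>0$. We study
$$\min\{Au,\ u-\varphi\}=0\quad\text{in }\mathbb R^n,\qquad A=L+b\cdot\nabla+q,\tag{1.1}$$
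where $Lu(x)=\mathrm{p.v.}\int(u(x)-u(x+y))K(y)\,dy$ has order $2s$. The model case is $L=(-\Delta)^s$.

### 1.1 Known results

**No drift.** Caffarelli, Salsa and Silvestre [CSS] proved that $u\in C^{1,s}$ and that the free boundary is $C^{1,\alpha}$ near regular points. General kernels are treated in [CRS, FRS2, RW].

**Subcritical drift, $s>1/2$.** Petrosyan and Pop [PP] proved that $u\in C^{1,s}$. Free boundary regularity is due to Garofalo, Petrosyan, Pop and Smit Vega Garcia [GPPS], and higher regularity to Kukuljan [K].

**Critical drift, $s=1/2$.** Fernández-Real and Ros-Oton [FR1] proved $C^{1,\alpha}$ regularity near regular points. Figalli, Ros-Oton and Serra [FRS2] obtained the optimal regularity of $u$.

**Supercritical drift, $s<1/2$.** The operator is not elliptic, and the methods above do not apply. According to [FR1], "one does not expect regularity results" here. The linear equation is studied in [EP, ZZ]. In dimension one, smooth fit is known to fail for some such processes [AK]. Ros-Oton and Torres-Latorre [RT] treated the parabolic problem for $\partial_t+L$, relying on the monotonicity $\partial_tu\ge0$, which has no counterpart in (1.1). For time-dependent obstacles, [ACM] gives regularity results for the time derivative. I know of no earlier regularity theory for the free boundary of (1.1) when $s<1/2$, $b\neq0$ and $n\ge2$.

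**Generic regularity.** This is known for $(-\Delta)^s$ without drift [FR2, CC], where singular points are generically absent for $n\le3$. Those proofs use the extension problem and monotonicity formulas.

### 1.2 New results

We assume that $0\le K\in C^1(\mathbb R^n\setminus\{0\})$ and
$$K(y)+|y||\nabla K(y)|\le\mu|y|^{-n-2s},\qquad K(y)\ge\mu^{-1}|y|^{-n-2s}\ \text{ for }|y|\le1.\tag{1.2}$$
If $s\ge1/2$, we also assume that $K$ is even. The *data* are $n,s,\mu,|b|,q$. We assume $\varphi\in C^2_b$ and $f:=-A\varphi\in C^{1,1}(\mathbb R^n)$, where all norms are global. This holds if $\varphi\in C^4_b$, or if $\varphi\in C^{2,1}$ and $s<1/2$.

Let $X_t=x-bt+Z_t$ be the Lévy process with generator $-L-b\cdot\nabla$. The solution of (1.1) is the value function $u(x)=\sup_\zeta\mathbb E_x[e^{-q\zeta}\varphi(X_\zeta)]$, where $\zeta$ ranges over stopping times. Put
$$v=u-\varphi,\qquad\Omega=\{v>0\},\qquad\Lambda=\{v=0\},\qquad\Gamma=\partial\Omega.$$
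Let $\tau=\inf\{t\ge0:X_t\in\Lambda\}$, and let $T(x)=\mathbb E_x\int_0^\tau e^{-qt}dt$ be the torsion function. Thus $AT=1$ in $\Omega$ and $T=0$ on $\Lambda$.

**Theorem 1 (free boundary regularity).** *Let $s\in(0,1)$. The function $v$ is Lipschitz and semiconvex. At every $z\in\Gamma$ the limit*
$$N(z)=\lim_{\Omega\ni x\to z}\frac{\nabla v(x)}{T(x)}$$
*exists, along points of differentiability. The regular set $\{z\in\Gamma:N(z)\ne0\}$ is relatively open. Near each regular point, $\Omega$ is the epigraph of a $C^{1,\alpha}$ function, with inward normal $\nu=N/|N|$. The exponent $\alpha>0$ depends only on the data.*

We call $\Sigma=\{z\in\Gamma:N(z)=0\}$ the singular set. For $(-\Delta)^s$ without drift, $T\asymp\operatorname{dist}(\cdot,\Lambda)^s$ in $C^{1,\alpha}$ domains, so our regular points are the usual ones. With supercritical drift, no single growth rate identifies them.

**Theorem 2 (behavior at regular points).** *Let $s<1/2$, let $z$ be regular, and put $d(x)=\max\{\nu(z)\cdot(x-z),0\}$.*

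*(a) If $b\cdot\nu(z)<0$, then $v=a\,d+O(|x-z|^{1+\alpha})$ for some $a>0$.*

*(b) If $b\cdot\nu(z)>0$, then $v=a\,d^2+O(|x-z|^{2+\alpha})$ for some $a>0$.*

**Theorem 3 (generic regularity).** *Let $s\in(0,1)$, and let $\Sigma_\lambda$ be the singular set for the obstacle $\varphi-\lambda$. For almost every $\lambda\in\mathbb R$, $\Sigma_\lambda$ is empty if $n\le2$, and $\mathcal H^{n-2}(\Sigma_\lambda)=0$ if $n\ge3$.*

**Theorem 4 (sharpness).** *Let $s<1/2$ and $b\ne0$. There is an open subset of $C^{2,1}(\mathbb R^n)$, containing smooth functions, whose obstacles have the following properties.*

*(a) $\Lambda$ is a convex body, $\Sigma=\emptyset$, and $u\notin C^1$.*

*(b) If $s<1/4$ and $n\ge2$, there are points of $\Gamma$ with $b\cdot\nu=0$. Near any such point, $\Gamma$ is not $C^{1,\gamma}$ for any $\gamma>\frac{2s}{1-2s}$.*

Theorems 1, 2 and 4 are new for $s<1/2$ and $b\neq 0$. To my knowledge, Theorem 3 is the first generic regularity result for nonlocal obstacle problems with drift or with general kernels, for any $s$. I do not treat variable drifts, find the best $\alpha$, or give a decay rate at singular points.

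### 1.3 Method

As in [CRS], regularity comes from a boundary Harnack inequality for the derivatives of $v$. For $s<1/2$ even the interior Harnack inequality is not scale invariant, so we use the nonlinear structure of the problem.

We follow a ball of radius $r$ along the drift for time $r^{2s}$, or until it lies in $\Lambda$. The key fact (Lemma 3.2) is that during this time the part of $v$ above its maximum on the ball changes in a controlled way. This holds however the free boundary moves.

Three ingredients are borrowed. The probabilistic formula for $\nabla v$ is familiar in optimal stopping; see [DS]. The two cases in Section 4 correspond to the accessible and inaccessible points of [BKK]. The covering argument for Theorem 3 is in the spirit of [M, FRS1].

## 2. Linear tools

Write $\sigma=2s$ and $k\star w(x)=\int w(x+y)k(y)\,dy$. Balls are closed. Constants depend only on the data unless we say otherwise. Multiplying $\varphi$ by a positive constant, we assume $|\nabla f|\le1$ and $|D^2f|\le1$.

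### 2.1 The gradient

Let $Gh(x)=\mathbb E_x\int_0^\tau e^{-qt}h(X_t)\,dt$. We use these standard facts [PS, Chapter I]: $\tau$ is optimal, and $e^{-qt}u(X_t)$ is a supermartingale that is a martingale up to time $\tau$. Hence $Av\ge f$ in distributions, with equality in $\Omega$. By Dynkin's formula,
$$v(x)=\sup_\zeta\mathbb E_x\int_0^\zeta e^{-qt}f(X_t)\,dt=Gf(x).\tag{2.1}$$

We have $T=G1$. Define $W=G\nabla f$, and $N=W/T$ in $\Omega$. Then $|W|\le T\le1/q$. Using at $x+\xi$ the stopping time that is optimal at $x$ gives
$$v(x+\xi)\ge v(x)+W(x)\cdot\xi-\tfrac12T(x)|\xi|^2\qquad(x,\xi\in\mathbb R^n).\tag{2.2}$$
So $v$ is Lipschitz and semiconvex, and $\nabla v=W$ wherever $v$ is differentiable. Also
$$(W(x+\xi)-W(x))\cdot\xi\ge-C|\xi|^2.\tag{2.3}$$
Averaging over the $\xi\in B_R$ within angle $\pi/3$ of $W(x)$, we get
$$|W(x)|\le CR^{-n}\int_{B_R(x)}|W|+CR.\tag{2.4}$$

### 2.2 Long jumps as a source term

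Fix a smooth radial $\psi$ with $0\le\psi\le1$, $\psi=0$ on $B_1$, and $\psi=1$ off $B_2$. For $R\le1/2$ put
$$K_R=\psi(\cdot/R)K+(1-\psi(\cdot/R))\mu^{-1}(2R)^{-n-\sigma},\qquad\phi_R(y)=(R^2+|y|^2)^{-\frac{n+\sigma}2}.$$
Then $K_R\le K$, with equality off $B_{2R}$, and $K_R\ge K_{R'}$ if $R'\ge2R$. Moreover,
$$K_R+(R+|y|)|\nabla K_R|\le C\phi_R,\qquad K_R\ge c\,\phi_R\ \text{ on }B_1.\tag{2.5}$$
The function $k_R=K_R-K_{2R}\ge0$ is supported in $B_{4R}$. Let $L_R$ be the operator with kernel $K-K_R$, and let $q_R=q+\int K_R\le CR^{-\sigma}$.

Call $w$ *admissible* if $w=aT+p\cdot W$ with $a\in\mathbb R$ and $p\in\mathbb R^n$. Then $w=Gh$ with $h=a+p\cdot\nabla f$, and we define
$$F_Rw=h+K_R\star w,\qquad M_R=F_RT\ge1.$$
By (2.5),
$$M_R\asymp1+\phi_R\star T,\qquad M_{R'}(x')\le CM_R(x)\ \text{ if }R'\ge R,\ |x-x'|\le10R',\tag{2.6}$$
$$R|\nabla F_Rw(x)|\le|p|R+C\int|w(x+y)|\frac{R}{R+|y|}\phi_R(y)\,dy.\tag{2.7}$$

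The process $X$ is the sum of a process $X'$ with generator $-L_R-b\cdot\nabla$ and an independent compound Poisson process with Lévy density $K_R$. Let $\tau'$ be the entry time of $X'$ into $\Lambda$. For every stopping time $\zeta\le\tau'$,
$$w(x)=\mathbb E_x\Big[\int_0^\zeta e^{-q_Rt}F_Rw(X'_t)\,dt+e^{-q_R\zeta}w(X'_\zeta)\Big].\tag{2.8}$$
For $\zeta=\tau'$ this follows by conditioning on the first jump of the compound Poisson process. The strong Markov property gives the general case.

### 2.3 Tubes

**From here to the end of Section 5, $\sigma<1$.** Since $v$ is bounded and Lipschitz,
$$g:=f-Lv-qv=(f+K_R\star v)-q_Rv-L_Rv\tag{2.9}$$
belongs to $C^{1-\sigma}$. Note that $\nabla(f+K_R\star v)=F_RW$.

We have $b\cdot\nabla v\ge g$, with equality in $\Omega$. Since $g$ is continuous, this holds along every line parallel to $b$. In particular $g\le0$ on $\Lambda$, because $0\ge v(z)-v(z-tb)\ge\int_0^tg(z-t'b)\,dt'$ for $z\in\Lambda$.

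Given $z$, put
$$z_t=z-tb,\qquad\mathcal T(r,\ell)=\bigcup_{0\le t\le\ell}B_r(z_t).$$

**Lemma 2.1.** *Let $r\le R\le1/2$, $0\le t<\ell$ and $x\in\Omega\cap B_{r/2}(z_t)$. There is $S\in(0,\ell]$ such that every admissible $w$ satisfies*
$$\frac{w(x)}S\ge\inf_{\mathcal T(r,\ell)}F_Rw-Cr^{-\sigma}\sup_{\mathcal T(3R,\ell)}w^--\frac1{\ell-t}\sup_{B_r(z_\ell)}w^-.$$

*Proof.* Start $X'$ at $x$ and put $Y_{t'}=X'_{t'}-z_{t+t'}$. This process has generator $-L_R$, and its jumps have length at most $2R$. Let $\zeta$ be the first time $t'$ at which $X'\in\Lambda$, or $|Y|\ge r$, or $t'=\ell-t$. Put $S=\mathbb E\int_0^\zeta e^{-q_Rt'}dt'$.

Let $\chi=\psi(2\,\cdot/r)$. Since $w=0$ on $\Lambda$ and $|Y_\zeta|\le3R$,
$$w^-(X'_\zeta)\le\chi(Y_\zeta)\sup_{\mathcal T(3R,\ell)}w^-+\frac\zeta{\ell-t}\sup_{B_r(z_\ell)}w^-.$$
We have $\chi(Y_0)=0$ and $|L_R\chi|\le Cr^{-\sigma}$. So Dynkin's formula gives $\mathbb E[e^{-q_R\zeta}\chi(Y_\zeta)]\le Cr^{-\sigma}S$. Also $\mathbb E[\zeta e^{-q_R\zeta}]\le S$. Insert these bounds in (2.8). ∎

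**Lemma 2.2.** *Let $w=Gh$ be admissible.*

*(a) For $t\ge0$,*
$$k_R\star w^+(z_t)\ge k_R\star w^+(z)-CtR^{-\sigma}\sup_{\mathcal T(6R,t)}\big(|F_Rw|+R^{-\sigma}|w|\big).$$

*(b) For $t\le R^\sigma$, we have $\|h\|_\infty+\phi_R\star w^+(z_t)\ge c\,(\|h\|_\infty+\phi_R\star w^+(z))$. In particular $M_R(z_t)\ge cM_R(z)$.*

*Proof.* Let $P_t$ be the semigroup of $X'$. Taking $\zeta=t\wedge\tau'$ in (2.8) gives $w^+\le P_tw^++\int_0^tP_{t'}|F_Rw|\,dt'$. Hence $b\cdot\nabla w^++L_Rw^+\le|F_Rw|$ in distributions, and
$$\tfrac d{dt}\,k_R\star w^+(z_t)\ge-k_R\star|F_Rw|(z_t)-|L_R^*k_R|\star w^+(z_t).$$
Since $|L_R^*k_R|\le CR^{-n-2\sigma}\mathbf 1_{B_{6R}}$, this proves (a).

In the same way, $b\cdot\nabla w^++Lw^+\le\|h\|_\infty$. Splitting the integral for $L^*\phi_R(x)$ at $|y|=(R+|x|)/2$ shows that $|L^*\phi_R|\le CR^{-\sigma}\phi_R$. So $m(t)=\|h\|_\infty+\phi_R\star w^+(z_t)$ satisfies $m'\ge-CR^{-\sigma}m$. This proves (b). ∎

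## 3. Control along the drift

Fix $z\in\Gamma$. For $r>0$ define
$$\ell(r)=\min\big\{r^\sigma,\ \inf\{t\ge0:B_r(z_t)\subset\Lambda\}\big\}>0,\qquad Q_r=\mathcal T(r,\ell(r)).$$
Both are nondecreasing in $r$. For $r\le R$ and $x\in\Omega\cap Q_{r/2}$, Lemma 2.1 gives $S\in(0,\ell(r)]$, independent of $w$, such that
$$\frac{w(x)}S\ge\inf_{Q_r}F_Rw-Cr^{-\sigma}\sup_{\mathcal T(3R,\ell(r))}w^-.\tag{3.1}$$
Indeed, if $\ell(r)<r^\sigma$, the last term in Lemma 2.1 vanishes. Otherwise $\ell(r)-t\ge(1-2^{-\sigma})r^\sigma$.

Now let $r$ be small. Let $\hat r$ be the largest number of the form $2^jr$ with $2^jr\le r^{\sigma/2}$, and put $\beta=\sigma(1-\sigma)/2$. Then $\hat r^{1-\sigma}+r^\sigma\hat r^{-1-\sigma}\le Cr^\beta$, and $|z_t-z|\le\hat r/4$ for $t\le r^\sigma$. Sums over $R$ run over the numbers $2^jr$. For admissible $w$ with bounded coefficients and $t\le r^\sigma$,
$$F_rw=F_{\hat r}w+\sum_{r\le R<\hat r}k_R\star w,\qquad|F_{\hat r}w(z_t)-F_{\hat r}w(z)|\le Cr^\beta,\tag{3.2}$$
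where the inequality follows from (2.7). Define
$$J_r(x)=\int|W(x+y)|\,\phi_r(y)\min\{1,\hat r/|y|\}\,dy,\qquad E_r=r^\beta+|F_rW|+J_r.$$
Since $|W|\le T$, we have $E_r\le CM_r$.

**Lemma 3.1.** *Let $x\in\mathbb R^n$ and $r\le R\le\hat r$. Then*
$$R^{-\sigma}|W|+|F_RW|+R|\nabla F_RW|\le CE_r(x)\ \text{ on }B_{10R}(x),\qquad\operatorname*{osc}_{B_{4R}(x)}g\le CRE_r(x).$$

*Proof.* The bounds for $W$ and $\nabla F_RW$ follow from (2.4) and (2.7). The bound for $F_RW$ then follows from $|F_RW(x)-F_rW(x)|\le CJ_r(x)$. For $g$, use (2.9) and $|L_Rv(x')|\le CR^{1-\sigma}\sup_{B_{2R}(x')}|W|$. ∎

The next lemma is the main nonlinear estimate. Put
$$\bar v(t)=\max_{B_r(z_t)}v,\qquad D(y,t)=v(z_t+y)-\bar v(t).$$

**Lemma 3.2.** *Let $E=E_r(z)$, $0\le t\le\ell(r)$ and $r\le R\le\hat r$. Then:*

*(a) $E_r(z_t)\le CE$.*

*(b) $|D^+(y,t)-D^+(y,0)|\le CtRE$ for $|y|\le4R$.*

*(c) $|k_R\star W(z_t)-k_R\star W(z)|\le C(r/R)^\sigma E+CR^{1-\sigma}$.*

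*Proof.* Choose $x_t\in B_r$ with $D(x_t,t)=0$. For $t<\ell(r)$ we have $\bar v(t)>0$, so $z_t+x_t\in\Omega$. The function $t'\mapsto v(z_{t'}+x_t)$ touches the Lipschitz function $\bar v$ from below at $t$. Hence $\bar v'(t)=-g(z_t+x_t)$ for a.e. $t$. Where $D(y,t)>0$, we also have $z_t+y\in\Omega$. Therefore
$$|\partial_tD^+(y,t)|\le|g(z_t+y)-g(z_t+x_t)|\le CRE_r(z_t)\qquad(|y|\le4R,\ \text{a.e. }t).\tag{3.3}$$

Let $a_R(t)=R^{-1}\max_{B_R}D^+(\cdot,t)$. We claim that
$$a_R(t)\le\sup_{B_R(z_t)}|W|\le C(a_{2R}(t)+R).\tag{3.4}$$
The first inequality holds because $\bar v(t)\ge v(z_t)$. For the second, apply (2.2) at $z_t+x_t$. It gives first $|W(z_t+x_t)|\le C(a_{2R}+R)$, and then $D\ge-CR(a_{2R}+R)$ on $B_R$. Since $D\le2Ra_{2R}$ on $B_{2R}$, applying (2.2) at an arbitrary point of $B_R(z_t)$ proves (3.4).

Put $j(t)=\sum_{r\le R\le\hat r}R^{-\sigma}a_R(t)$. By (3.4) and (2.4), $j(0)\le CE$.

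In the integral $J_r(z_t)$, the region $|y|\le\hat r/2$ contributes at most $C(j(t)+r^\beta)$, by (3.4). The rest contributes at most $CJ_r(z)$, since $|z_t-z|\le\hat r/4$. Next,
$$|F_rW(z_t)|\le|F_{\hat r}W(z_t)|+CJ_r(z_t),$$
and $|F_{\hat r}W(z_t)|\le CE$ by Lemma 3.1 at $z$. Thus $E_r(z_t)\le C(E+j(t))$.

By (3.3), $|j'|\le Cr^{-\sigma}(E+j)$. Since $\ell(r)\le r^\sigma$, Gronwall's inequality gives $j\le CE$. This proves (a), and (b) follows from (3.3).

Finally, (2.2) at $z_t+x_t$, Lemma 3.1 and (a) give $D^-(y,t)\le C(r^\sigma RE+R^2)$ for $|y|\le4R$. With (b), this yields $|D(y,t)-D(y,0)|\le C(r^\sigma RE+R^2)$. Since $k_R\star W(z_t)=-\int D(y,t)\nabla k_R(y)\,dy$, we obtain (c). ∎

Apply (3.1) with $R=r$ to $\pm W_i$, and use Lemmas 3.1 and 3.2(a). This gives
$$|W(x)|\le CE_r(z)\,S\qquad(x\in\Omega\cap Q_{r/2}).\tag{3.5}$$

## 4. The dichotomy

**Proposition 4.1.** *Let $z\in\Gamma$. Either $N(x)\to0$ as $\Omega\ni x\to z$, or there are a unit vector $e$ and $p_0>0$ such that $e\cdot W\ge p_0T$ in a neighborhood of $z$.*

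*Proof.* Assume that $N$ does not tend to $0$. Write $M_r=M_r(z)$. The symbol $o(\cdot)$ refers to $r\to0$.

**Step 1.** We find a unit vector $e$ and $\eta>0$ such that $w=e\cdot W$ satisfies
$$F_rw(z)=(\eta+o(1))M_r,\qquad\int_{B_r(z)}|\eta T-w|=o(r^{n+\sigma}M_r).\tag{4.1}$$

Let $M_0=1+K\star T(z)$. Suppose first that $M_0<\infty$. By dominated convergence, $M_r\to M_0$, $J_r(z)\to0$, $r^{-n-\sigma}\int_{B_r(z)}T\to0$, and $F_rW(z)$ has a limit $\kappa$.

By (3.1), $T(x)\ge S$. So (3.5) gives $|N|\le CE_r(z)$ on $\Omega\cap B_{r/2}(z)$. Since $E_r(z)\to|\kappa|$, we must have $\kappa\ne0$. Then (4.1) holds with $e=\kappa/|\kappa|$ and $\eta=|\kappa|/M_0$.

Suppose now that $M_0=\infty$, so $M_r\to\infty$. Let $\eta=\limsup_{x\to z}|N(x)|$, and choose $x_k\to z$ with $N(x_k)\to\eta e$. For $\delta\in(0,1)$, the function $\tilde w=(\eta+\delta)T-w$ is nonnegative near $z$. For small $r$, (2.5) and Lemma 2.2(b) give
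$$F_r\tilde w\ge c\,\phi_r\star\tilde w^+(z)-C_\delta\quad\text{on }Q_r.$$
For large $k$, (3.1) and (3.5) at $x_k$ therefore yield
$$c\,\phi_r\star\tilde w^+(z)-C_\delta\le\frac{\tilde w(x_k)}S\le\frac{4\delta}\eta\,\frac{|W(x_k)|}S\le\frac{C\delta}\eta M_r.$$
Also $\phi_r\star\tilde w^-(z)\le C_\delta$. Since $\delta$ is arbitrary, $\phi_r\star|\eta T-w|(z)=o(M_r)$. This implies (4.1).

**Step 2.** We show that for each fixed $H\ge1$, uniformly in $t\le\ell(r)$,
$$w\ge-CtM_r-o(r^\sigma M_r)\quad\text{on }B_{Hr}(z_t),\tag{4.2}$$
where $C$ does not depend on $H$.

The functions $V_r(y)=v(z+ry)/(r^{1+\sigma}M_r)$ vanish at $0$ and are locally uniformly Lipschitz, by Lemma 3.1. By (4.1) and (2.6), $(\partial_eV_r)^-\to0$ in $L^1_{\rm loc}$. So every subsequential limit of $V_r$ is nondecreasing in the direction $e$.

Fix $H'\ge H$ and let $|y|\le Hr$. By Lemmas 3.1 and 3.2(a), $|D(y,t)|\le C_Hr^{1+\sigma}M_r$. The monotonicity of the limits then gives
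$$D^+(y-H're,0)\le(C_H+o(1))r^{1+\sigma}M_r.$$
By (2.2) and Lemma 3.2(b),
$$\begin{aligned}-H'r\,w(z_t+y)&\le D(y-H're,t)-D(y,t)+C(H'r)^2\\&\le(2C_H+o(1))r^{1+\sigma}M_r+CtH'rM_r.\end{aligned}$$
Divide by $H'r$. Since $H'$ is arbitrarily large, (4.2) follows.

**Step 3.** We show that, uniformly in $t\le\ell(r)$,
$$F_rw(z_t)\ge(\eta-Ctr^{-\sigma}-o(1))M_r.\tag{4.3}$$
Expand $F_rw(z_t)-F_rw(z)$ using (3.2). By Lemma 3.2(c), the terms with $R\ge Hr$ have total size at most $CH^{-\sigma}M_r+Cr^\beta$. For $R<Hr$, use Lemma 2.2(a) for $w^+$ and (4.2) for $w^-$:
$$k_R\star w(z_t)\ge k_R\star w(z)-CtR^{-\sigma}M_r-o(M_r).$$
Sum over $R$ and use (4.1). Since $H$ is arbitrarily large, (4.3) follows.

**Step 4.** Apply Lemma 2.1 with radii $\varepsilon r\le r$, with $t=0$, and with $\ell=\min\{\ell(r),\delta r^\sigma\}$. By (4.2), (4.3) and the gradient bound in Lemma 3.1, every $x\in\Omega\cap B_{\varepsilon r/2}(z)$ satisfies
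$$\frac{w(x)}S\ge\big(\eta-C\varepsilon-C\delta\varepsilon^{-\sigma}-o(1)\big)M_r-\frac1\ell\sup_{B_r(z_\ell)}w^-.$$
Fix $\varepsilon$, and then $\delta$, so that the bracket is at least $\eta/2$ for small $r$.

Suppose that $\sup_{B_r(z_\ell)}w^-\le\eta\ell M_r/4$ for one such $r$. Then $w(x)\ge\eta S/4$. Lemma 2.1 applied to $-T$ gives $T(x)\le C_rS$. So $w\ge p_0T$ near $z$, as required.

**Step 5.** Suppose instead that this condition fails for all small $r$. We derive a contradiction.

The ball $B_r(z_\ell)$ then meets $\Omega$, so $\ell=\delta r^\sigma$. Thus for every small $t$, with $r=(t/\delta)^{1/\sigma}$, there is $y_t\in B_r$ such that $w(z_t+y_t)\le-\eta tM_r/4$. On the other hand, $|W(z_t+y_t)|\le CtM_r/\delta$. So there is a fixed $\gamma\in(0,\min\{\eta,1\})$ for which $p_t=W(z_t+y_t)$ satisfies
$$-e\cdot p_t\ge\gamma|p_t|,\qquad|p_t|\ge\gamma t.$$
In the rest of the proof, constants may depend on $\gamma$ and $\delta$.

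Let $R$ be small and $C_1R\le t\le c_1R^\sigma$, where $c_1\le1$ is chosen so that $|y_t|\le\gamma R/4$. For $y\in B_{\gamma R/4}(-Re)$ put $\xi=y-y_t$. Then $|\xi+Re|\le\gamma R/2$, so $p_t\cdot\xi\ge\gamma^2C_1R^2/2$. If $C_1$ is large, (2.2) and (2.3) give $v(z_t+y)>0$ and $W(z_t+y)\cdot\xi>0$. The last inequality implies
$$w\le\gamma|W|/2\le\eta T/2\quad\text{at }z_t+y.\tag{4.4}$$

So the moving ball $B_{\gamma R/4}(z_t-Re)$ lies in $\Omega$ for $C_1R\le t\le c_1R^\sigma$. On it, $F_RT\ge cM_R$, by Lemma 2.2(b) and (2.6).

Start $X'$ at a point of $B^*=B_{\gamma R/8}(z_{C_1R}-Re)$. The expected total length of its jumps up to time $t$ is at most $CtR^{1-\sigma}$. With probability at least $1/2$, it therefore stays in the moving ball for a time $cR^\sigma$. By (2.8), $T\ge cR^\sigma M_R$ on $B^*$. With (4.4),
$$\int_{B^*}|\eta T-w|\ge cR^{n+\sigma}M_R.$$
Since $B^*\subset B_{CR}(z)$, this contradicts (4.1). ∎

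## 5. A boundary Harnack inequality

**Proposition 5.1.** *Let $U$ be a neighborhood of $z^0\in\Gamma$. Suppose that, for a unit vector $e$ and positive constants $p_0,\Theta,r_0$,*
$$e\cdot W\ge p_0T\ \text{ in }U,\qquad E_r\le\Theta p_0M_r\ \text{ on }\Gamma\cap U\ \text{ for }r\le r_0.\tag{5.1}$$
*Then there are $\alpha\in(0,\beta/2]$, depending only on $\Theta$ and the data, and $C'<\infty$ such that*
$$\operatorname*{osc}_{\Omega\cap B_r(z)}N\le C'r^\alpha\qquad\text{for all }r>0\text{ and all }z\in\Gamma\text{ near }z^0.$$

*Proof.* Constants may depend on $\Theta$. Put $\omega=e\cdot W/p_0$, so that $\omega\ge T$ in $U$. For small $r$, $t\le\ell(r)$ and $r\le R\le\hat r$, we claim that
$$R^{-\sigma}(T+\omega)+|F_R\omega|+M_R\le CM_r(z)\quad\text{on }B_{10R}(z_t).\tag{5.2}$$
Lemmas 3.1 and 3.2(a) bound the first two terms. For the third, split $\phi_r\star T(z_t)$ at $|y|=\hat r$. The inner part is at most $J_r(z_t)/p_0\le CM_r(z)$. The outer part is at most $C\phi_r\star T(z)$. Now (2.6) gives (5.2).

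**The induction.** We choose $\varepsilon$, $\alpha$ and $\rho_0$ small, in this order. The constants $C,c$ below do not depend on them. Put $\vartheta=\varepsilon^2/2$ and $\rho_k=\vartheta^k\rho_0$, and require $\alpha\le\beta/2$ and $\vartheta^\alpha\ge1/2$. Fix a component $N_i$. We prove that
$$\operatorname*{osc}_{\Omega\cap Q_{\rho_k}}N_i\le2\vartheta^{k\alpha}\qquad(k\in\mathbb Z).\tag{5.3}$$
This suffices because $B_r(z)\subset Q_r$. For $k\le0$ it follows from $|N|\le1$.

Assume (5.3) up to some $k\ge0$, and set
$$\rho=\rho_k,\quad\eta=2\vartheta^{k\alpha}\ge\rho^\alpha,\quad r=\varepsilon\rho,\quad\ell=\ell(\varepsilon r),\quad M=M_r(z).$$
Let $m=\inf_{\Omega\cap Q_\rho}N_i$. The functions $W_i-mT$ and $(m+\eta)T-W_i$ are nonnegative on $Q_\rho$, and their sum is $\eta T$. So one of them, which we call $w$, satisfies
$$F_rw(z)\ge\eta M/2.\tag{5.4}$$
By the induction hypothesis,
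$$|w|\le\eta_RT\ \text{ on }Q_R\ \text{ for all }R>0,\qquad\eta_R:=\min\{4,\ 3\eta\max(1,R/\rho)^\alpha\}.$$
We shall extend the lower bound (5.4) to all of $Q_{\varepsilon r}$.

**Variation across the tube.** Let $t\le\ell$ and $r\le R\le\hat r$. We have $\eta_R\ge R$, and $\eta_{R'}\le(R'/R)\eta_R$ for $R'\ge R$. So (2.7) and (5.2) give
$$R|\nabla F_Rw|\le C\eta_RM\quad\text{on }B_{6R}(z_t).\tag{5.5}$$
Let $\Phi=\max_{t\le\ell}|F_rw(z_t)|$. Since $|F_Rw(z_t)-F_rw(z_t)|\le C\eta_RM$, we get
$$|F_Rw|+R^{-\sigma}|w|\le\Phi+C\eta_RM\quad\text{on }\mathcal T(6R,\ell).\tag{5.6}$$

**Variation along the tube.** Fix $t\le\ell\le(\varepsilon r)^\sigma$. For admissible $w'$ write $\Delta_Rw'=k_R\star w'(z_t)-k_R\star w'(z)$. Put
$$\mathcal E_R=\varepsilon^\sigma(r/R)^\sigma(\Phi+\eta_RM).$$
We apply Lemma 2.2(a), with (5.2) and (5.6), to functions that are nonnegative on $\mathcal T(6R,\ell)$.

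Applied to $\omega-T$ and combined with Lemma 3.2(c), it gives
$$\Delta_RT\le\Delta_R\omega+C(r/R)^\sigma M\le C(r/R)^\sigma M+CR^{1-\sigma}/p_0.$$
Applied to $\eta_{6R}T\pm w$, it gives $|\Delta_Rw|\le\eta_{6R}\Delta_RT+C\mathcal E_R$. Hence
$$|\Delta_Rw|\le C\eta_R(r/R)^\sigma M+CR^{1-\sigma}/p_0+C\mathcal E_R.\tag{5.7}$$
If $6R\le\rho$, it applies to $w$ itself and gives
$$\Delta_Rw\ge-C\mathcal E_R.\tag{5.8}$$

Since $\alpha\le\sigma/2$,
$$\sum_{R\ge r}\eta_R(r/R)^\sigma\le C\eta,\qquad\sum_{R>\rho/6}\eta_R(r/R)^\sigma\le C\varepsilon^\sigma\eta.$$
Also $r^\beta\le\rho_0^{\beta/2}\eta$. If $\rho_0$ is small, the terms $CR^{1-\sigma}/p_0$ and the error in (3.2) therefore add up to at most $\varepsilon\eta$.

Summing (5.7) in (3.2) gives $\Phi\le F_rw(z)+C\eta M+C\varepsilon^\sigma\Phi$. For small $\varepsilon$, (5.4) then implies $\Phi\le CF_rw(z)$. Now sum again, using (5.8) for $R\le\rho/6$ and (5.7) for the other $R$:
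$$F_rw(z_t)\ge F_rw(z)-C\varepsilon^\sigma(\Phi+\eta M)\ge(1-C\varepsilon^\sigma)F_rw(z).$$
By (5.4) and (5.5), we can fix $\varepsilon$ so that $F_rw\ge\eta M/4$ on $Q_{\varepsilon r}$.

**Conclusion.** Apply (3.1), with radii $\varepsilon r\le r$, to $w$ and to $-T$. For $x\in\Omega\cap Q_{\varepsilon r/2}$ we obtain
$$w(x)\ge\eta MS/4,\qquad T(x)\le C\varepsilon^{-\sigma}MS.$$
Thus $w\ge c\,\varepsilon^\sigma\eta T$ on $Q_{\rho_{k+1}}$. The oscillation of $N_i$ there is at most $(1-c\varepsilon^\sigma)\eta$. Choosing $\alpha$ with $\vartheta^\alpha\ge1-c\varepsilon^\sigma$ closes the induction. ∎

Since $E_r\le CM_r$, the second alternative of Proposition 4.1 implies (5.1) with $\Theta=C/p_0$. So $N$ has a nonzero limit at such a point. The next lemma will remove the dependence of $\alpha$ on $p_0$.

**Lemma 5.2.** *If the second alternative of Proposition 4.1 holds at $z$, then $F_rW(z)/M_r(z)\to N(z)$ as $r\to0$.*

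*Proof.* If $M_0=1+K\star T(z)$ is infinite, this follows from the continuity of $N$ at $z$.

Suppose $M_0<\infty$, and allow constants to depend on $z$. For a unit vector $e'$, let $w=e'\cdot(W-N(z)T)$ and $a=\lim_{r\to0}F_rw(z)$. Given $\delta>0$, choose $\rho$ such that $|w|\le\delta T$ on $B_{3\rho}(z)$.

For small $r$, (5.2) gives $|F_rw-F_\rho w|\le C\delta$ on $Q_r$, and $|w|\le C\delta r^\sigma$ on $\mathcal T(3r,\ell(r))$. Since $F_\rho w$ is continuous, $F_rw\ge a-C\delta$ on $Q_r$ for small $r$. Applying (3.1) to $w$ and $-T$ gives
$$(a-C\delta)S\le w(x)\le\delta T(x)\le C\delta S.$$
Hence $a\le0$ for every $e'$, which proves the lemma. ∎

## 6. Proof of Theorem 1

We first show that $N$ has a limit at every point of $\Gamma$, and that near each regular point
$$|N(x)-N(z)|\le C'|x-z|^\alpha\qquad(z\in\Gamma,\ x\in\Omega),\tag{6.1}$$
with $\alpha$ depending only on the data.

**The case $s<1/2$.** The limit exists by Propositions 4.1 and 5.1. Let $p=N(z^0)\ne0$. By Lemma 5.2, there is $\rho$ such that $|N-p|\le|p|/2$ in $\Omega\cap B_{3\rho}(z^0)$, and $|F_\rho W|<2|p|M_\rho$ at $z^0$. By continuity, the last inequality holds at all nearby points $z$.

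For $r\le\rho/2$, the kernel $K_r-K_\rho$ is nonnegative and supported in $B_{2\rho}$. Hence $|F_rW(z)|\le2|p|M_r(z)$. Also $J_r(z)\le C|p|M_r(z)+C_\rho\hat r$. So (5.1) holds with $e=p/|p|$, with $p_0=|p|/2$, and with $\Theta$ depending only on the data. Proposition 5.1 gives (6.1).

**The case $s\ge1/2$.** Here tubes are not needed. The proof of Lemma 2.1 works with $z_t=z$ and $\ell=\infty$, because $|L_R\chi+b\cdot\nabla\chi|\le Cr^{-\sigma}$ when $\sigma\ge1$. It gives
$$\frac{w(x)}S\ge\inf_{B_r(z)}F_Rw-Cr^{-\sigma}\sup_{B_{3R}(z)}w^-\qquad(x\in\Omega\cap B_{r/2}(z)).\tag{6.2}$$

For an even kernel comparable to $|y|^{-n-\sigma}$, the density of $Z_t$ is at most $C\min\{t^{-n/\sigma},t|y|^{-n-\sigma}\}$ for $t\le1$ [CK]. This upper bound also holds under (1.2). Indeed, add independent jumps with density $|y|^{-n-\sigma}\mathbf 1_{|y|>1}$, and note that with probability at least $c$ none occurs before time $1$.

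Take $t=r^\sigma\le r$. Then $X_t-x$ has density at most $Cr^\sigma\phi_r$, and so
$$T(x)\le t+\mathbb E_xT(X_t)\le Cr^\sigma M_r(x).\tag{6.3}$$

Now run the induction (5.3) at any $z\in\Gamma$, with $Q_R=B_R(z)$. Choose $w$ as in (5.4). By (2.6) and (2.7), $r|\nabla F_rw|\le C\eta M$ on $B_r(z)$. Hence $F_rw\ge\eta M/4$ on $B_{\varepsilon r}(z)$ for small $\varepsilon$. By (6.2) and (6.3), $w\ge\eta MS/4$ and $T\le C\varepsilon^{-\sigma}MS$ on $\Omega\cap B_{\varepsilon r/2}(z)$. The induction closes as before, and (6.1) holds at every $z\in\Gamma$.

**The free boundary.** The limit $N$ is continuous on $\Gamma$, so the regular set is open. Near a regular point $z^0$, the function $v$ is nondecreasing in all directions close to $\nu(z^0)$. Hence $\Omega$ is a Lipschitz epigraph there.

Let $z\in\Gamma$ be near $z^0$. Dividing (2.2) by $T(x)$ and letting $x\to z$ gives $N(z)\cdot(y-z)\le\frac12|y-z|^2$ for all $y\in\Lambda$.

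In the other direction, let $y$ be near $z$ with $\nu(z)\cdot(y-z)<-C''|y-z|^{1+\alpha}$, where $C''$ is large. By (6.1), $v$ is nondecreasing along the segment from $y$ to $z$, so $v(y)=0$. The condition on $y$ is open, so $y$ is interior to $\Lambda$.

Therefore $|\nu(z)\cdot(y-z)|\le C''|y-z|^{1+\alpha}$ for all $y,z\in\Gamma$ near $z^0$. The graph is $C^{1,\alpha}$, with normal $\nu$. ∎

## 7. Proof of Theorem 2

Constants may depend on $z$. Write $\nu=\nu(z)$, and recall that $\alpha<1-\sigma$.

Separating the jumps longer than $\rho$ from the others gives $\mathbb P(\sup_{t'\le t}|Z_{t'}|\ge\rho)\le Ct\rho^{-\sigma}$. By the Borel–Cantelli lemma, almost surely,
$$|Z_t|=o(t^\gamma)\quad\text{as }t\to0,\qquad\text{for each }\gamma<1/\sigma.\tag{7.1}$$

**(a)** Near $z$, the function $v$ is nondecreasing in all directions close to $-b$. Use (7.1) with $\gamma=1$. There is $t_0>0$ such that, from any $x\in\Omega$ near $z$, the process stays in $\Omega$ up to time $t_0$ with probability at least $1/2$. So $T\ge c$ in $\Omega$ near $z$.

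Almost everywhere in $\Omega$ we have $g=b\cdot W=T\,b\cdot N$. Hence $g(z)<0$, and
$$\nabla v=\frac{gN}{b\cdot N}=a\nu+O(|x-z|^\alpha)\quad\text{a.e. in }\Omega,\qquad a=\frac{g(z)}{b\cdot\nu}>0.$$
Integrating from $\Gamma$ in the direction $\nu$ proves (a).

**(b)** Now $B_r(z_{Cr})\subset\Lambda$ for small $r$, so $\ell(r)\le Cr$. By (3.1) and (5.2), $T\le CrM_r(z)$ on $B_{r/2}(z)$. For small $\rho$ and $r\le\rho$, it follows from (2.6) that
$$M_r(z)\le C_\rho+C\sum_{r\le R\le\rho}R^{1-\sigma}M_R(z)\le C_\rho+C\rho^{1-\sigma}M_r(z).$$
So $M_r(z)$ is bounded, and $|W|\le T\le C|x-z|$. In particular $g(z)=0$. By Lemma 5.2, $\kappa=\lim F_rW(z)$ is a positive multiple of $\nu$.

The linear bound on $W$ and (2.7) give $F_rW=\kappa+O(r^{1-\sigma})$ on $B_r(z)$. It also gives $q_rv+|L_rv|\le Cr^{2-\sigma}$ there. By (2.9),
$$g(x)=\kappa\cdot(x-z)+O(|x-z|^{2-\sigma}).$$
For $x\in\Omega$ near $z$, the ray $x-tb$ first meets $\Lambda$ at $t(x)=d(x)/(b\cdot\nu)+O(|x-z|^{1+\alpha})$. Hence
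$$v(x)=\int_0^{t(x)}g(x-tb)\,dt=\frac{|\kappa|}{2\,b\cdot\nu}\,d(x)^2+O(|x-z|^{2+\alpha}).$$
On $\Lambda$ the expansion holds because $d=O(|x-z|^2)$ there. ∎

## 8. Proof of Theorem 3

The obstacle $\varphi-\lambda$ corresponds to the source $f+q\lambda$. The argument for (2.2) therefore gives, for $x\in\Omega_\lambda$,
$$v_{\lambda'}(x+\xi)\ge T_\lambda(x)\big[q(\lambda'-\lambda)+N_\lambda(x)\cdot\xi-\tfrac12|\xi|^2\big].$$
Let $z\in\Sigma_\lambda$ and $z'\in\Sigma_{\lambda'}$. Take $\xi=z'-x$, divide by $T_\lambda(x)$, and let $x\to z$. Exchanging the roles of $z$ and $z'$ as well, we obtain
$$|\lambda-\lambda'|\le\frac{|z-z'|^2}{2q}.\tag{8.1}$$
So $\lambda$ is a function of $z$ on $\bigcup_\lambda\Sigma_\lambda$. It extends, still satisfying (8.1), to the closure $Y$ of this set.

Let $z$ be a Lebesgue density point of $Y$, and let $k\in\mathbb N$. Any $z'\in Y$ close enough to $z$ can be joined to $z$ through points of $Y$ in $k$ steps, each of length at most $3|z-z'|/k$. Adding (8.1) over the steps shows that $|\lambda(z')-\lambda(z)|=o(|z'-z|^2)$.

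Fix a ball $B$ and $\varepsilon\in(0,1)$. By Vitali's theorem, almost all of $Y\cap B$ can be covered by disjoint balls that meet $B$, have radii $r_i\le1$, and on which $\lambda$ oscillates by at most $\varepsilon r_i^2$. Cover the remaining null set by balls with $\sum r_i^n\le\varepsilon$, and use (8.1) on those.

Let $I_i$ be the smallest closed interval containing the values of $\lambda$ on the $i$-th ball of the combined cover. Then
$$\int_{\mathbb R}\sum_ir_i^{n-2}\,\mathbf 1_{I_i}(\lambda)\,d\lambda\le C_B\,\varepsilon.$$
Along $\varepsilon=2^{-j}$, the integrand tends to $0$ for almost every $\lambda$. For such $\lambda$, the set $\Sigma_\lambda\cap B$ has covers by balls with $\sum r_i^{n-2}$ arbitrarily small. If $n\ge3$, it is $\mathcal H^{n-2}$-null. If $n\le2$, each term of the sum is at least $1$, so the set is empty. ∎

## 9. Proof of Theorem 4

Choose $f_0\in C_b^\infty$ with $f_0=|x|^2-1$ on $B_{10}$ and $f_0\ge1$ off $B_{3/2}$. For a large fixed $R$, consider the obstacles for which $f=-A\varphi$ satisfies $\|f(R\,\cdot)-f_0\|_{C^{1,1}}<1/4$. They form an open subset of $C^{2,1}$. It contains the smooth function $\varphi(x)=-\mathbb E_x\int_0^\infty e^{-qt}f_0(X_t/R)\,dt$.

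**(a)** Let $\rho\ge1$ and $\chi=\psi(2\,\cdot/\rho)$. Then $|L\chi+b\cdot\nabla\chi|\le C\rho^{-\sigma}$. Apply Dynkin's formula to $\chi$, up to the minimum of $\tau$ and the exit time from $B_\rho$. This gives
$$G\mathbf 1_{\mathbb R^n\setminus B_\rho}\le C\rho^{-\sigma}T\quad\text{on }B_{\rho/2}.\tag{9.1}$$

Since $f\le-1/2$ on $B_{R/2}$, we get $v=Gf\le(-\frac12+CR^{-\sigma})T\le0$ on $B_{R/4}$. On $\Lambda$ we have $f\le g\le0$. Hence $B_{R/4}\subset\Lambda\subset B_{3R/2}$.

Next, $D^2f\ge\frac74R^{-2}I$ on $B_{10R}$, and $|D^2f|\le CR^{-2}$ everywhere. Repeat the proof of (2.2), using (9.1) with $\rho=6R$. For large $R$ we obtain
$$v(x+\xi)\ge T(x)\Big[N(x)\cdot\xi+\frac{|\xi|^2}{2R^2}\Big]\qquad(x\in\Omega\cap B_{2R},\ |\xi|\le4R).\tag{9.2}$$
It follows that
$$N(z)\cdot(y-z)+\frac{|y-z|^2}{2R^2}\le0\qquad(z\in\Gamma,\ y\in\Lambda).\tag{9.3}$$
Taking $y=0$ shows that $N(z)\ne0$, so $\Sigma=\emptyset$.

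The compact set $\Lambda$ has nonempty interior and a supporting hyperplane at each boundary point. So it is a convex body, and every unit vector occurs as a normal. At a point with $b\cdot\nu<0$, Theorem 2(a) shows that $u$ is not differentiable.

**(b)** Since $n\ge2$, there are points $z\in\Gamma$ with $b\cdot\nu(z)=0$. Fix one, and write $\nu=\nu(z)$. Since $\sigma<1/2$, (7.1) gives $|Z_t|=o(t^2)$.

Start the process at $x=z+\varepsilon\nu\in\Omega$. Then
$$N(z)\cdot(X_t-z)\ge-|N(z)||Z_t|,\qquad|X_t-z|\ge|b|t-|Z_t|.$$
By (9.3), with probability at least $1/2$ the process avoids $\Lambda$ up to a time $t_0>0$ independent of $\varepsilon$. Thus $T(z+\varepsilon\nu)\ge c$.

Take $\xi=tb$ in (9.2) and let $\varepsilon\to0$. This gives $v(z+tb)\ge ct^2$ for small $t>0$.

On the other hand, $g\le0$ on $\Lambda$ and $g\in C^{1-\sigma}$, so $g\le C\operatorname{dist}(\cdot,\Lambda)^{1-\sigma}$. By convexity, $\operatorname{dist}(z+tb,\Lambda)$ is nondecreasing for $t\ge0$. Therefore
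$$ct^2\le v(z+tb)=\int_0^tg(z+t'b)\,dt'\le Ct\operatorname{dist}(z+tb,\Lambda)^{1-\sigma}.$$
Hence $\operatorname{dist}(z+tb,\Lambda)\ge ct^{1/(1-\sigma)}$.

The vector $b$ is tangent to $\Gamma$ at $z$. If $\Gamma$ is $C^{1,\gamma}$ near $z$, with $\gamma\le1$, this distance is $O(t^{1+\gamma})$. So $\gamma\le\frac{\sigma}{1-\sigma}=\frac{2s}{1-2s}$. ∎
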